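\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,inner=3.2cm,outer=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainresult}{Main result}
\newtheorem{question}{Question}
\newtheorem{conclusion}[thm]{Conclusion}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Bd}{\mathbb{B}}
\newcommand{\Cs}{\ensuremath{\mathrm{C}^*}}
\newcommand{\Ca}{\mathrm{C}_a}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Simpl}{\mathfrak{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
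\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}

\title{Generalized asymptotic algebras and the non-existence\\ of a generic separable \Cs-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A positive answer to Kirchberg's embedding problem would have made the Cuntz algebra $\cO_2$ the generic separable unital \Cs-algebra in the sense of Baire category. The recent negative answer leaves the question of whether another algebra plays this role.

We show that none does. Every isomorphism class is meager, so there is no enforceable \Cs-algebra. We also solve the LLP embedding problem in the negative: there is a finitely generated \Cs-algebra which embeds into no ultraproduct of \Cs-algebras with the local lifting property.

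Both results come from an invariant of approximate group representations, whose construction can be phrased as tensoring maps into generalized asymptotic algebras with a non-separable \Cs-algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

Several classes of separable structures have a member whose isomorphism class is comeager in the space of all of them. For Banach spaces up to isometry it is the Gurari\u{\i} space \cite{CDDK22}. For unital \Cs-algebras the question was taken up by Goldbring \cite{Gol21}, who calls such a member the \emph{enforceable} \Cs-algebra.

For a long time the natural candidate was $\cO_2$. It contains all separable exact \Cs-algebras \cite{KP00}. No separable \Cs-algebra contains all separable ones \cite{JP95}, but some are \emph{locally universal}, which means that every separable \Cs-algebra embeds into an ultrapower of them. Kirchberg's embedding problem asked whether $\cO_2$ is locally universal (see \cite{GS15}), and Goldbring proved that this is equivalent to $\cO_2$ being enforceable. A weaker version, the \emph{LLP embedding problem} of Goldbring and Sinclair, only asks for a locally universal algebra with Kirchberg's local lifting property (cf.\ \cite{GS15,Gol21}).

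Kirchberg's problem was settled in September 2026. A preprint of OpenAI \cite{OAI26} exhibits a full group \Cs-algebra which has no unital embedding into an ultrapower of a nuclear \Cs-algebra. This is the closest earlier result to ours. It excludes $\cO_2$, but it does not exclude a non-nuclear generic algebra, nor a locally universal algebra with the local lifting property. \emph{This paper rules out both.}

\subsection{Why approximations lose information and how to prevent it}

To show that no isomorphism class is comeager, we need an invariant which takes only countably many values inside a given separable algebra and which cannot be determined by finitely many norm estimates. For groups, the word problem of a finite tuple does this job (cf.\ \cite{Hod85}). Indeed, finitely many equations and inequations can force it to be undecidable \cite{Mil81}, whereas a word problem that they determine completely is decidable.

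For \Cs-algebras this argument breaks down at once. A norm estimate only makes a relation hold up to some $\varepsilon>0$, and the errors add up along a derivation. Long derivations therefore yield nothing.

Our remedy can be phrased in the language developed by Wulff \cite{Wul22} for $\mathrm E$-theory of non-separable \Cs-algebras. There, an approximation process along an arbitrary filter is treated as a single $*$-homomorphism into a \emph{generalized asymptotic algebra}, and such a $*$-homomorphism can be tensored maximally with any \Cs-algebra, separable or not. We apply this to approximate representations $u$ of a group $\Gamma$ that contains a Kazhdan group $G$. As the second factor we take the algebra of all bounded operators on a sum of finite dimensional representations $\rho_h$ of $G$. One exact identity in the tensor product then turns into infinitely many estimates with a common error bound.

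These estimates say that the norm of the average of the operators $u_g\otimes\rho_h(g)$ over the generators of $G$ is either close to $1$ or far from it, and that the alternative does not change under certain moves $h\mapsto th$. Since the outcome of each step is a yes or a no, errors do not add up. We arrange the moves so that they encode derivations in a finitely presented group. In this way a \emph{single} approximate representation determines a non-recursive set, which we call its \emph{pattern}.

Wulff parametrizes asymptotics over a directed set $\fm$ by the full simplex on $\fm$, which gives the \emph{simpltotic algebras} $\Simpl^\fm B$. The tails of this simplex are connected, and so patterns are preserved by embeddings into simpltotic algebras, although they are not preserved by embeddings into ultrapowers. These are the only parts of \cite{Wul22} that we need; the $\mathrm E$-theory groups themselves will not appear.

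Several other ingredients have a history. Testing against finite dimensional representations of a Kazhdan group goes back to Wassermann \cite{Was91}, and Manuilov and Thomsen \cite{MT07} used it for asymptotic morphisms and homotopies. Our use of the lifting property follows arguments of Kirchberg \cite{Kir94} and of Junge and Pisier \cite{JP95}; see also \cite{ISW20}. The undecidability comes from the constructions of Higman and Mihailova \cite{LS77} and from Miller's use of recursively inseparable sets \cite{Mil81}. Our proofs do not rely on \cite{OAI26}. We have not compared the two constructions in detail and claim no priority for what they may have in common.

\subsection{Results and remaining questions}

The space $\cN$ of separable unital \Cs-algebras is recalled in Section~\ref{sec:generic}.

\begin{mainresult}
The following statements hold.
\begin{itemize}
\item Let $E$ be a separable unital \Cs-algebra. The algebras which embed unitally into $E$, or into $\Simpl^\fm E$ for some directed set $\fm$, form a meager subset of $\cN$. In particular, there is no enforceable \Cs-algebra (Theorem~\ref{thm:generic} and Corollary~\ref{cor:enforceable}).
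\item No locally universal \Cs-algebra has a computable presentation (Theorem~\ref{thm:computable}).
\item There is a finitely generated \Cs-algebra which embeds into no ultraproduct and no inductive limit of \Cs-algebras with the local lifting property (Theorem~\ref{thm:LLP} and Corollary~\ref{cor:LLP}).
\end{itemize}
\end{mainresult}

The last statement is proved for the larger class of \Cs-algebras which embed locally into $\Cs(\F_\infty)$. This class contains all nuclear algebras, so the negative answer to Kirchberg's problem is a special case. For comparison, Enders and Shulman \cite{ES24} showed that $\Cs(\F_n\times\F_n)$ is an inductive limit of algebras with the lifting property.

Our estimates are in operator norm, and we do not know a tracial version of them. We therefore leave the following question from \cite{Gol21} unanswered.

\begin{question}
Is there an enforceable $\mathrm{II}_1$ factor?
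\end{question}

Blackadar \cite{Bla85} asked whether every separable \Cs-algebra is an inductive limit of semiprojective ones. By Corollary~\ref{cor:LLP}, a positive answer to the next question would refute this.

\begin{question}
Does every semiprojective \Cs-algebra embed locally into $\Cs(\F_\infty)$?
\end{question}

\section{Conventions}

Unless stated otherwise, \Cs-algebras, subalgebras and embeddings are unital, and representations of groups are unitary. The symbol $\otimes$ denotes the spatial tensor product and $\otimes_{\max}$ the maximal one. We write $\Tr$ for the trace of a matrix and $\tr$ for the normalized trace.

The symbols $\Q_3$ and $\Z_3$ stand for the $3$-adic numbers and integers. We fix a character $\psi$ of $\Q_3$ with kernel $\Z_3$.

\section{Generalized asymptotic algebras}

\begin{defn}[{cf.\ \cite[Section 3]{Wul22}}]
Let $X$ be a topological space with a filter and let $B$ be a \Cs-algebra. The \emph{generalized asymptotic algebra} $\Ca(X;B)$ is the algebra of bounded continuous functions $X\to B$ modulo those which tend to zero along the filter. If $X$ is discrete, we allow the algebra to depend on the point and write $\Ca(X;B_x)$.
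\end{defn}

Ultraproducts are examples, and so are the algebras $\Ca(\fm;B_m)$, where a directed set $\fm$ carries the filter of its tails. The \emph{simpltotic algebra} is $\Simpl^\fm B\coloneqq\Ca(|\Delta^\fm|;B)$. Here $|\Delta^\fm|$ is the realization of the full simplicial complex on $\fm$, and its filter is generated by the subcomplexes spanned by the tails of $\fm$. If $\fm$ has one element, then $\Simpl^\fm B=B$.

The norm of a matrix over a generalized asymptotic algebra is the limit superior, along the filter, of the norms of a representative. By polar decomposition, a unitary can be represented on some member of the filter by a continuous function with unitary values.

\begin{lem}[{cf.\ \cite[Section 6]{Wul22}}]\label{lem:tensor}
Let $\Phi\colon C\to\Ca(X;B_x)$ be a $*$-homomorphism and let $D$ be any \Cs-algebra. There is a $*$-homomorphism
\[C\otimes_{\max}D\to\Ca(X;B_x\otimes_{\max}D)\]
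which maps $c\otimes d$ to the class of $x\mapsto c_x\otimes d$ whenever $x\mapsto c_x$ represents $\Phi(c)$.
\end{lem}

\begin{proof}
The maps $c\mapsto[x\mapsto c_x\otimes1]$ and $d\mapsto[x\mapsto1\otimes d]$ are $*$-homomorphisms with commuting images.
\end{proof}

\section{A group and its test representations}

\subsection{Construction}

Let $F\subset\SL_2(\Z[\frac13])$ be the group generated by
\[\mathsf a\coloneqq\frac13\begin{pmatrix}9&0\\0&1\end{pmatrix}\,,\qquad
\mathsf b\coloneqq\frac13\begin{pmatrix}5&4\\4&5\end{pmatrix}\,.\]

\begin{lem}\label{lem:free}
The group $F$ is free on $\mathsf a,\mathsf b$ and $F\cap M_2(\Z_3)=\{1\}$. If $w\in F$ has length $|w|$, then $3^{|w|}w$ is an integer matrix.
\end{lem}

\begin{proof}
The matrices $3\mathsf a,3\mathsf a^{-1},3\mathsf b,3\mathsf b^{-1}$ are integral. Modulo $3$ they have the form $\pm yy^{\top}$, where $y$ is the column vector $(0,1)$, $(1,0)$, $(1,-1)$, $(1,1)$, respectively. The scalar product of two of these vectors vanishes modulo $3$ only if the two letters are inverse to each other. So $3^{|w|}w$ is non-zero modulo $3$ for every non-empty reduced word $w$, and hence $w\notin M_2(\Z_3)$.
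\end{proof}

\begin{lem}[{cf.\ \cite{Mil81}}]\label{lem:inseparable}
There are a subgroup $N\subset F$, which is the normal closure of a finite set, and an element $w_*\in F\setminus N$ such that no set $Z$ with $N\subset Z\subset F\setminus Nw_*$ is recursive.
\end{lem}

\begin{proof}
Choose disjoint recursively enumerable sets $K_0,K_1\subset\N$ which no recursive set separates. In the group
\[\langle c,c_0,c_1,\dots\mid c_n=c\ (n\in K_0),\ c_n=1\ (n\in K_1)\rangle\]
we have $c\neq1$, as a homomorphism to $\Z$ shows. The Higman--Neumann--Neumann construction \cite[Theorem IV.3.1]{LS77} embeds a countable group into a two-generator group by substituting explicit words for the generators in the relators. In our case the result is recursively presented, so it embeds into a finitely presented group by Higman's theorem \cite[Theorem IV.7.1]{LS77}. Applying the first construction again, we obtain an embedding into a group $F/N$ with finitely many relators.

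Thus we have a word $w_*$ representing $c$ and a computable sequence of words $w_n$ representing the $c_n$. For $Z$ as in the statement, the set $\{n\mid w_n\in Z\}$ contains $K_1$ and misses $K_0$.
\end{proof}

Define
\begin{align*}
H&\coloneqq\{3^m\diag(y,y')\mid m\in\Z,\ y,y'\in F,\ y^{-1}y'\in N\}\subset\GL_4(\Z[\tfrac13])\,,\\
\Lambda&\coloneqq M_4(\Z)\cap\GL_4(\Z[\tfrac13])\,,\\
h(w)&\coloneqq3^{|w|}\diag(1,w)\in\Lambda\qquad(w\in F)\,.
\end{align*}
As in Mihailova's construction, the group $H$ is generated by the scalar $3$, by $\diag(\mathsf a,\mathsf a)$ and $\diag(\mathsf b,\mathsf b)$, and by the $\diag(1,r)$ for the finitely many normal generators $r$ of $N$. Multiplying by powers of $3$, we obtain a finite generating set $T$ of $H$ which lies in the monoid $\Lambda$ and contains the scalar $3$.

\begin{lem}\label{lem:orbits}
Let $w,w'\in F$.
\begin{enumerate}
\item If $w'\in Nw$, then $h(w')\in Hh(w)$.
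\item If $th(w)\in\GL_4(\Z_3)$ for some $t\in H$, then $w\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part holds because $\diag(1,w'w^{-1})\in H$. For the second, write $t=3^m\diag(y,y')$. The determinant of $th(w)$ is a unit of $\Z_3$, so $m+|w|=0$. Lemma~\ref{lem:free} now gives $y=y'w=1$, and hence $w^{-1}=y^{-1}y'\in N$.
\end{proof}

Let $H\times\SL_4(\Z)$ act on matrices by $(t,\gamma)\cdot v=tv\gamma^{-1}$ and put
\[V\coloneqq M_4(\Z)\,,\qquad G\coloneqq V\rtimes\SL_4(\Z)\ \subset\ \Gamma\coloneqq M_4(\Z[\tfrac13])\rtimes(H\times\SL_4(\Z))\,.\]
Then $\Gamma$ is generated by $G$ and $T$. The group $\Z^4\rtimes\SL_4(\Z)$ has property (T) \cite[Example 1.7.4]{BHV08}, and $G$ is, as a set, the product of four subgroups isomorphic to it, one for each row. Hence all affine isometric actions of $G$ on Hilbert spaces have bounded orbits, and $G$ has property (T) by the Delorme--Guichardet theorem.

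Each $h\in\Lambda$ defines an injective endomorphism $\alpha_h(v,\gamma)\coloneqq(hv,\gamma)$ of $G$ whose image has finite index. Let $g_1,\dots,g_d$ represent the cosets in $G/\alpha_h(G)$. For a representation $\sigma$ of $G$ on $W$, we denote by $I_h\sigma$ the representation induced from $\sigma\circ\alpha_h^{-1}$. It acts on $W^d$, and if $j_1,\dots,j_d$ are the inclusions of the summands, then
\begin{equation}\label{eq:induced}
(I_h\sigma)(g)\,j_i=j_l\,\sigma(g')\qquad\text{whenever }gg_i=g_l\alpha_h(g')\,.
\end{equation}
Induction in stages gives $I_hI_{h'}\sigma\cong I_{hh'}\sigma$.

Write $L\coloneqq M_4(\Z_3)$ and $\chi_\xi(v)\coloneqq\psi(\Tr(\xi v))$ for $\xi\in M_4(\Q_3)$. The map $\xi\mapsto\chi_\xi$ identifies $M_4(\Q_3)/L$ with the group of characters of $V$ whose order is a power of $3$. The compact open set
\[\Omega\coloneqq\tfrac13\GL_4(\Z_3)\]
satisfies $\Omega+L=\Omega=-\Omega$. We let $\Gamma$ act on $L^2(\Omega H)$, taken with respect to the additive Haar measure, by
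\[(\pi(v)f)(\xi)=\chi_\xi(v)f(\xi)\,,\qquad(\pi(t,\gamma)f)(\xi)=|\det t|_3^{2}\,f(\gamma^{-1}\xi t)\,.\]

\begin{defn}\label{defn:A}
Let $A$ be the \Cs-algebra generated by $\pi(\Gamma)$. Let $\rho$ be the restriction of $\pi|_G$ to the finite dimensional space of $L$-periodic functions supported in $\Omega$. The \emph{test representations} are $\rho_h\coloneqq I_h\rho$ for $h\in\Lambda$.
\end{defn}

In the basis of indicator functions, $\rho$ consists of monomial matrices whose non-zero entries are cube roots of unity. By \eqref{eq:induced} the same is true for $\rho_h$, and these matrices can be computed from $h$.

\subsection{Properties}

\begin{lem}\label{lem:characters}
The restriction $\rho_h|_V$ is the sum of the characters $\chi_\xi$ with $\xi\in\Omega h^{-1}/L$, each occurring once.
\end{lem}

\begin{proof}
Note that $\Omega h^{-1}+L=\Omega h^{-1}$, because $Lh\subset L$. The claim is clear for $h=1$. Since $G=V\alpha_h(G)$ and $V\cap\alpha_h(G)=hV$, the representation $\rho_h|_V$ is induced from $hV$. It therefore contains a character $\chi$ as often as $\rho|_V$ contains $v\mapsto\chi(hv)$. As $V/hV$ is a $3$-group, only characters of the form $\chi_\xi$ occur, and $\chi_\xi(hv)=\chi_{\xi h}(v)$.
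\end{proof}

\begin{lem}\label{lem:model}
The representation $\pi|_G\otimes\rho$ has a non-zero invariant vector, whereas $\pi|_G\otimes\rho_{h(w_*)}$ has none.
\end{lem}

\begin{proof}
The antiunitary map $f\mapsto\overline{f(-\,\cdot\,)}$ commutes with $\rho$. Hence $\pi|_G$ contains $\rho\cong\bar\rho$, which proves the first claim.

Suppose that $\pi|_G\otimes\rho_h$ has a non-zero invariant vector. By Lemma~\ref{lem:characters} there are $\xi\in\Omega h^{-1}$ and a non-zero $f\in L^2(\Omega H)$ on which $V$ acts by $\chi_{-\xi}$. Then $f$ is supported in $-\xi+L\subset\Omega h^{-1}$. So $\Omega h^{-1}$ meets $\Omega t$ for some $t\in H$, that is, $th\in\GL_4(\Z_3)$. For $h=h(w_*)$ this contradicts Lemma~\ref{lem:orbits}.
\end{proof}

The next lemma is only needed in Section~\ref{sec:LLP}.

\begin{lem}\label{lem:regular}
Fix $h\in\Lambda$ and let $\tau_k$ be a non-zero subrepresentation of $\rho_{3^kh}$ for each $k\in\N$. Then $\tr\tau_k(g)\to0$ for every $g\in G\setminus\{1\}$.
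\end{lem}

\begin{proof}
An element $(v,\gamma)$ maps the eigenline of $\chi_\xi$ to that of $\chi_{\gamma\xi}$. By Lemma~\ref{lem:characters}, $\tau_k$ is the sum of the eigenlines over a finite set $\Xi_k\subset\Omega(3^kh)^{-1}/L$. This set is invariant under $\SL_4(\Z)$ and hence under its closure $\SL_4(\Z_3)$. Every $\xi\in\Omega(3^kh)^{-1}$ satisfies $\xi^{-1}\in3^{k+1}L$.

If $\gamma\xi-\xi\in L$, then $\gamma-1\in3^{k+1}L$. So for $\gamma\neq1$ and large $k$ no eigenline is fixed, and the trace of $\tau_k(v,\gamma)$ is zero.

Now let $g=(v,1)$. Choose $i$ such that the $i$-th column $v_i$ of $v$ is non-zero, and choose $l\neq i$. The substitution $\xi\mapsto(1+e_{il})\xi$ permutes $\Xi_k$, preserves the entry $(\xi v)_{li}$ and multiplies $\chi_\xi(v)$ by $\psi((\xi v)_{li})$. Therefore the $\xi$ with $(\xi v)_{li}\notin\Z_3$ contribute zero to the trace, and $|\tr\tau_k(g)|$ is at most the proportion of $\xi\in\Xi_k$ with $(\xi v)_{li}\in\Z_3$.

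In the maximum norm we have $|\xi v_i|_3\geq3^{k+1}|v_i|_3$. For Haar random $\gamma\in\SL_4(\Z_3)$, the vector $\gamma\xi v_i$ is uniformly distributed on the sphere of radius $|\xi v_i|_3$. Its $l$-th coordinate thus lies in $\Z_3$ with probability at most $2/|\xi v_i|_3$. This tends to zero uniformly in $\xi$.
\end{proof}

\section{Patterns of approximate representations}

Fix a finite symmetric generating set $\Sigma\ni1$ of $G$. By property (T) there is a rational number $\kappa\in(0,\frac14)$ such that, for every representation $U$ of $G$,
\begin{equation}\label{eq:gap}
\Bigl\|\frac1{|\Sigma|}\sum_{g\in\Sigma}U(g)\Bigr\|\leq1-4\kappa\quad\text{on the complement of the invariant vectors.}
\end{equation}
We also fix $\delta\in(0,\kappa)$ so small that $\eta\coloneqq(4\delta|\Sigma|)^{1/2}$ satisfies
\begin{equation}\label{eq:delta}
2\eta+4\sqrt\eta/\kappa<\kappa\,.
\end{equation}
This condition will be used in Section~\ref{sec:LLP}. For elements $(u_g)_{g\in\Sigma}$ of a \Cs-algebra and a representation $\sigma$ of $G$ we write
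\[M(u,\sigma)\coloneqq\frac1{|\Sigma|}\sum_{g\in\Sigma}u_g\otimes\sigma(g)\,.\]

Let $S\subset\Gamma$ consist of $\Sigma$ and all elements $g_it$, where $t\in T$ and $g_1,\dots,g_d$ are the chosen representatives of $G/\alpha_t(G)$. This is a finite generating set of $\Gamma$.

\begin{defn}
Let $R$ be a finite set of words in $S^{\pm1}$ which are trivial in $\Gamma$, and let $\varepsilon>0$. An \emph{$(R,\varepsilon)$-representation} in a \Cs-algebra is a tuple $u=(u_s)_{s\in S}$ of unitaries with $\|r(u)-1\|<\varepsilon$ for all $r\in R$.

We say that $h\in\Lambda$ is \emph{present} in $u$ if $\|M(u,\rho_h)\|>1-\delta$, and \emph{absent} if $\|M(u,\rho_h)\|<1-3\kappa$.
\end{defn}

\begin{thm}\label{thm:rigidity}
There is a pair $(R,\varepsilon)$ such that every $(R,\varepsilon)$-representation in every \Cs-algebra has the following properties.
\begin{enumerate}
\item Every $h\in\Lambda$ is present or absent.
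\item If $h,h'\in\Lambda$ and $h'\in Hh$, then $h$ is present if and only if $h'$ is present.
\end{enumerate}
\end{thm}

The point is that $(R,\varepsilon)$ does not depend on $h$ and $h'$. For the proof, let $\sigma\coloneqq\bigoplus_{h\in\Lambda}\rho_h$, let $W$ be its Hilbert space and put $D\coloneqq\Bd(W)$. For each $t\in T$ we fix a unitary $W^d\cong W$, so that the operators in \eqref{eq:induced} for $I_t\sigma$ belong to $D$. If $u$ is a tuple of unitaries, then
\[z_t(u)\coloneqq d^{-1/2}\sum_{i=1}^du_{g_it}\otimes j_i\]
is an isometry. The following lemma is a form of Frobenius reciprocity.

\begin{lem}\label{lem:Frobenius}
Let $u$ be the canonical tuple in $\Cs(\Gamma)$ and let $t\in T$. In $\Cs(\Gamma)\otimes_{\max}D$, the absolute values $|M(u,\sigma)|$ and $|M(u,I_t\sigma)|$ have spectrum in $[0,1-4\kappa]\cup\{1\}$. Their spectral projections $P$ and $P'$ at $1$ satisfy $z_t(u)Pz_t(u)^*=P'$.
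\end{lem}

\begin{proof}
Represent the tensor product faithfully on a Hilbert space. Then $U(g)\coloneqq g\otimes\sigma(g)$ and $U'(g)\coloneqq g\otimes(I_t\sigma)(g)$ are representations of $G$. By \eqref{eq:gap} the spectra are as claimed, and $P,P'$ project onto the invariant vectors of $U,U'$.

The isometries $z_i\coloneqq g_it\otimes j_i$ have orthogonal ranges which span the whole space. Since $\alpha_t$ is conjugation by $t$ in $\Gamma$, formula \eqref{eq:induced} gives
\[U'(g)z_i=z_lU(g')\qquad\text{whenever }gg_i=g_l\alpha_t(g')\,.\]
Every triple $(i,l,g')$ occurs for some $g\in G$. Hence a vector $\sum_iz_i\zeta_i$ is $U'$-invariant if and only if $\zeta_l=U(g')\zeta_i$ for all $i,l,g'$. This means that all $\zeta_i$ are equal to one $U$-invariant vector. So $z_t(u)$ maps the range of $P$ onto the range of $P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
It suffices to obtain the second property for $h'=th$ with $t\in T$. Indeed, suppose that $h'=t_n^{\pm1}\cdots t_1^{\pm1}h$. Since $3\in T$, we may multiply $h$ and $h'$ by a high power of $3$, and then all partial products lie in $\Lambda$.

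The pairs $(R,\varepsilon)$ form a directed set $\fm$. Assume that for each $m\in\fm$ there is an $m$-representation $u^m$, in some algebra $B_m$, which violates the first property or this special case of the second. Together these tuples define a $*$-homomorphism $\Cs(\Gamma)\to\Ca(\fm;B_m)$. Lemma~\ref{lem:tensor} turns it into a $*$-homomorphism
\[\Cs(\Gamma)\otimes_{\max}D\to\Ca(\fm;B_m\otimes_{\max}D)\,.\]

Choose continuous functions $b,f\colon[0,1]\to[0,1]$ as follows. The function $b$ equals $1$ on $[1-3\kappa,1-\delta]$ and vanishes on $[0,1-4\kappa]\cup\{1\}$. The function $f$ vanishes on $[0,1-3\kappa]$ and equals $1$ on $[1-\delta,1]$. By Lemma~\ref{lem:Frobenius}, the elements
\[b(|M(u^m,\sigma)|)\qquad\text{and}\qquad z_t(u^m)\,f(|M(u^m,\sigma)|)\,z_t(u^m)^*-f(|M(u^m,I_t\sigma)|)\]
tend to zero along $\fm$. Choose $u=u^m$ for which they have norm less than $1$ for all $t\in T$.

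Now pass to the spatial tensor product. There these operators are block diagonal with respect to $\sigma=\bigoplus_h\rho_h$ and $I_t\sigma=\bigoplus_hI_t\rho_h\cong\bigoplus_h\rho_{th}$. The first estimate shows that the spectrum of each $|M(u,\rho_h)|$ misses $[1-3\kappa,1-\delta]$. So every $h$ is present or absent, and $f(|M(u,\rho_h)|)$ has norm $1$ or $0$ accordingly. Since the blocks of $z_t(u)$ are isometries, the second estimate shows that these norms for $h$ and $th$ differ by less than $1$. They are therefore equal, which contradicts the choice of $u^m$.
\end{proof}

From now on $(R,\varepsilon)$ is fixed as in the theorem.

\begin{defn}
The \emph{pattern} of an $(R,\varepsilon)$-representation $u$ is
\[Z(u)\coloneqq\{w\in F\mid h(w)\text{ is present in }u\}\,.\]
We call $u$ a \emph{witness} if $1\in Z(u)$ and $w_*\notin Z(u)$. The set of patterns of all witnesses in a \Cs-algebra $B$ is denoted by $\cZ(B)$.
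\end{defn}

Note that being a witness amounts to finitely many strict norm inequalities on a tuple of unitaries.

\begin{prop}\label{prop:patterns}
Patterns and witnesses have the following properties.
\begin{enumerate}
\item The pattern of a witness is not recursive.
\item Two $(R,\varepsilon)$-representations with $\max_s\|u_s-u'_s\|<2\kappa$ have the same pattern. In particular, $\cZ(B)$ is countable if $B$ is separable.
\item If the algebra $A$ of Definition~\ref{defn:A} embeds into $\Ca(X;B_x)$, then some $B_x$ contains a witness. In particular, every locally universal algebra contains one.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:rigidity} and Lemma~\ref{lem:orbits}, a pattern is a union of cosets of $N$. The first part thus follows from Lemma~\ref{lem:inseparable}. The second part holds because the gap between presence and absence is longer than $2\kappa$.

For the third part, let $u\coloneqq(\pi(s))_{s\in S}$. By Lemma~\ref{lem:model} and \eqref{eq:gap} we have $\|M(u,\rho)\|=1$ and $\|M(u,\rho_{h(w_*)})\|\leq1-4\kappa$. Represent the image of $u$ by tuples of unitaries $u(x)$. On some member of the filter these are $(R,\varepsilon)$-representations in which $h(w_*)$ is absent. Since $\limsup_x\|M(u(x),\rho)\|=1$, one of them is a witness.
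\end{proof}

\begin{prop}\label{prop:simpltotic}
If $B$ embeds into $\Simpl^\fm E$ for some directed set $\fm$, then $\cZ(B)\subset\cZ(E)$.
\end{prop}

\begin{proof}
Let $u$ be a witness in $B$. On some tail of $|\Delta^\fm|$, its image is represented by a continuous family $u(x)$ of $(R,\varepsilon)$-representations in $E$. The tail is connected, so all $u(x)$ have the same pattern $Z$ by Proposition~\ref{prop:patterns}. The number
\[\|M(u,\rho_{h(w)})\|=\limsup_x\|M(u(x),\rho_{h(w)})\|\]
is at least $1-\delta$ for $w\in Z$ and at most $1-3\kappa$ otherwise. Hence $Z=Z(u)$, and the $u(x)$ are witnesses.
\end{proof}

\section{The space of separable \Cs-algebras}\label{sec:generic}

Let $\cP$ be the free unital $*$-algebra on variables $x_1,x_2,\dots$ over the field $\Q(i,\sqrt3)$. This field is dense in $\C$ and contains the matrix entries of all test representations.

\begin{defn}
Let $\cN$ be the set of \Cs-seminorms $\nu$ on $\cP$ with $\nu(1)=1$ and $\nu(x_i)\leq1$ for all $i$, equipped with the topology of pointwise convergence. The completion of $\cP$ with respect to $\nu$ is denoted by $B_\nu$.

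A subset of $\cN$ is \emph{effectively closed} if it is defined by a recursively enumerable list of inequalities $r\leq\nu(q)\leq r'$ with $q\in\cP$ and $r,r'\in\Q$.
\end{defn}

The space $\cN$ is compact and metrizable, and every non-zero separable \Cs-algebra is isomorphic to some $B_\nu$. Finite lists of strict rational inequalities define a countable basis of open sets. Every non-empty open set contains a non-empty effectively closed set.

The following fact is standard, cf.\ \cite{Gol21}.

\begin{lem}\label{lem:locallyuniversal}
The algebra $B_\nu$ is locally universal for a comeager set of $\nu$.
\end{lem}

\begin{proof}
For a non-empty basic open set $\cV$, let $\cV^{(j)}$ be defined by the same inequalities with each $x_i$ replaced by $x_{i+j}$. The open set $\bigcup_j\cV^{(j)}$ is dense, because satisfiable conditions on disjoint sets of variables can be satisfied together in a tensor product. Suppose that $\nu$ lies in all of these countably many dense open sets. Then every satisfiable finite list of strict inequalities has a solution by contractions in $B_\nu$. Solving more and more precise lists describing a given $B_{\nu'}$, we obtain an embedding of $B_{\nu'}$ into an ultrapower of $B_\nu$.
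\end{proof}

For $p=(p_s)_{s\in S}\in\cP^S$, let $\cU_p$ be the set of all $\nu$ such that $B_\nu$ contains a witness $u$ with $\max_s\|u_s-p_s\|<\kappa$. For such $\nu$ and $u$, the norm in matrices over $B_\nu$ satisfies
\begin{equation}\label{eq:threshold}
\begin{aligned}
\|M(p,\rho_{h(w)})\|&>1-2\kappa&&\text{if }w\in Z(u)\,,\\
\|M(p,\rho_{h(w)})\|&<1-2\kappa&&\text{if }w\notin Z(u)\,.
\end{aligned}
\end{equation}
So $Z_p(\nu)\coloneqq Z(u)$ does not depend on the choice of $u$. Every element of $\cZ(B_\nu)$ is of the form $Z_p(\nu)$ for some $p$.

\begin{lem}\label{lem:continuous}
The set $\cU_p$ is open and the map $Z_p\colon\cU_p\to\{0,1\}^F$ is continuous.
\end{lem}

\begin{proof}
Let $\nu_k\to\nu\in\cU_p$. Sending polynomials to constant sequences embeds $B_\nu$ into $\Ca(\N;B_{\nu_k})$, and the same holds along every subsequence. Thus the norm of a matrix over $B_\nu$ is the limit of the norms of any representing sequence.

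Represent a witness for $\nu\in\cU_p$ by tuples of unitaries in the $B_{\nu_k}$. They satisfy the finitely many strict inequalities in the definition of $\cU_p$ for large $k$, so $\nu_k\in\cU_p$. By \eqref{eq:threshold}, each coordinate of $Z_p(\nu_k)$ eventually agrees with that of $Z_p(\nu)$.
\end{proof}

\begin{lem}\label{lem:effective}
The map $Z_p$ is not constant on any non-empty effectively closed set $\cK\subset\cU_p$.
\end{lem}

\begin{proof}
Suppose that it has the constant value $Z$. We describe an algorithm which decides whether a given $w\in F$ lies in $Z$. This contradicts Proposition~\ref{prop:patterns}.

Compute $n\coloneqq\dim\rho_{h(w)}$ and $c_w\coloneqq M(p,\rho_{h(w)})\in M_n(\cP)$. Consider one real unknown $\lambda_c$ for each $c\in M_n(\cP)$, subject to the following constraints:
\begin{itemize}
\item the function $c\mapsto\lambda_c$ is a \Cs-seminorm on $M_n(\cP)$;
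\item its restriction to the upper left corner is an element $\nu$ of $\cK$;
\item $\lambda_c$ lies between $0$ and the sum of the absolute values of all coefficients of $c$.
\end{itemize}
The completion of $M_n(\cP)$ in such a seminorm is $M_n(B_\nu)$. So the solutions are exactly the matrix norms belonging to the points of $\cK$.

Form two systems by adding the constraint $\lambda_{c_w}\leq1-2\kappa$ or $\lambda_{c_w}\geq1-2\kappa$, respectively. By \eqref{eq:threshold} exactly one of them is unsolvable, namely the first if $w\in Z$ and the second if $w\notin Z$.

Each system is a list, recursively enumerable uniformly in $w$, of closed semialgebraic conditions with algebraic coefficients on finitely many unknowns each. By Tychonoff's theorem, it is unsolvable if and only if some finite subsystem is unsolvable. Solvability of a finite subsystem is decidable by Tarski's theorem on real closed fields. The algorithm runs through the finite subsystems of both systems until it finds an unsolvable one.
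\end{proof}

\begin{thm}\label{thm:generic}
Let $E$ be a separable \Cs-algebra. For a comeager set of $\nu\in\cN$, the algebra $B_\nu$ is locally universal, and no locally universal subalgebra of $B_\nu$ embeds into $\Simpl^\fm E$ for any directed set $\fm$. In particular, $B_\nu$ does not embed into $E$.
\end{thm}

\begin{proof}
The fibers of $Z_p$ are closed in the open set $\cU_p$ by Lemma~\ref{lem:continuous}, and they have empty interior by Lemma~\ref{lem:effective}. So they are nowhere dense in $\cN$. Since $\cP^S$ and $\cZ(E)$ are countable, the set
\[\{\nu\mid\cZ(B_\nu)\cap\cZ(E)\neq\emptyset\}=\bigcup_{p\in\cP^S}\ \bigcup_{Z\in\cZ(E)}Z_p^{-1}(Z)\]
is meager. Let $\nu$ lie outside this set and inside the comeager set of Lemma~\ref{lem:locallyuniversal}. A locally universal subalgebra $B\subset B_\nu$ contains a witness by Proposition~\ref{prop:patterns}. Its pattern lies in $\cZ(B_\nu)$ and hence not in $\cZ(E)$. By Proposition~\ref{prop:simpltotic}, $B$ does not embed into $\Simpl^\fm E$.
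\end{proof}

In the game of \cite{Gol21}, two players take turns extending a satisfiable finite list of strict norm estimates. In other words, they choose a decreasing sequence of non-empty basic open sets in $\cN$. Either player can ensure that these shrink to a single point $\nu$. An algebra $E$ is \emph{enforceable} if the second player can ensure in addition that $B_\nu\cong E$.

\begin{cor}\label{cor:enforceable}
Every isomorphism class is meager in $\cN$, and there is no enforceable \Cs-algebra. Moreover, no locally universal \Cs-algebra embeds into all separable locally universal ones.
\end{cor}

\begin{proof}
The first and the last claim follow directly from Theorem~\ref{thm:generic}. Given a separable $E$, the comeager set of that theorem contains an intersection of a sequence of dense open sets. In the $n$-th round the first player chooses a basic open set of diameter less than $1/n$ whose closure lies in the previous move and in the $n$-th dense open set. This ensures $B_\nu\not\cong E$.
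\end{proof}

A \emph{computable presentation} of $B$ is an isomorphism $B\cong B_\nu$ such that an algorithm computes $\nu(q)$ from $q$ to any prescribed precision. A tracial counterpart of the next theorem was obtained by different methods in \cite{AM25}.

\begin{thm}\label{thm:computable}
No locally universal \Cs-algebra has a computable presentation.
\end{thm}

\begin{proof}
If $B_\nu$ is locally universal, then $\nu\in\cU_p$ for some $p$ by Proposition~\ref{prop:patterns}. If $\nu$ is computable, then $\{\nu\}$ is effectively closed. By Lemma~\ref{lem:effective} these cannot both hold.
\end{proof}

\section{The local lifting property in the light of patterns}\label{sec:LLP}

A \Cs-algebra $B$ has the \emph{local lifting property} (LLP) if every unital completely positive map from $B$ into a quotient of a \Cs-algebra has a unital completely positive lift on each finite dimensional operator system in $B$. For the full \Cs-algebra $\Cs(\F_\infty)$ of the countably generated free group, such lifts exist on the whole algebra by a theorem of Kirchberg \cite[Theorem 13.1.3]{BO08}.

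\begin{defn}[{cf.\ \cite{JP95,Roy26}}]
A \Cs-algebra $B$, unital or not, \emph{embeds locally} into $\Cs(\F_\infty)$ if every finite dimensional subspace of $B$ admits injective complete contractions $\theta$ into $\Cs(\F_\infty)$ with $\|\theta^{-1}\|_{\mathrm{cb}}$ arbitrarily close to $1$.
\end{defn}

This property passes to subalgebras. It follows from the LLP, because local lifts along a surjection from the full \Cs-algebra of a free group are complete isometries. It also holds for exact algebras, whose finite dimensional subspaces embed almost completely isometrically into matrix algebras.

The next lemma says that such algebras cannot tell apart two sequences of representations which both converge to the regular character.

\begin{lem}\label{lem:comparison}
Let $B$ embed locally into $\Cs(\F_\infty)$ and let $(u_g)_{g\in\Sigma}$ be contractions in $B$. Let $\tau_k,\tau'_k$ be finite dimensional representations of $G$, the $\tau_k$ irreducible, such that $\tr\tau_k(g)\to0$ and $\tr\tau'_k(g)\to0$ for all $g\neq1$. If $\|M(u,\tau_k)\|>1-\delta$ for all $k$, then $\|M(u,\tau'_k)\|>1-2\kappa$ for some $k$.
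\end{lem}

\begin{proof}
Local embeddability provides contractions $y_g\in\Cs(\F_\infty)$ such that
\[\|M(y,\tau_k)\|>1-2\delta\qquad\text{and}\qquad\|M(y,\tau'_k)\|\leq\|M(u,\tau'_k)\|\]
for all $k$. Represent $\Cs(\F_\infty)$ faithfully on a Hilbert space $K$.

Fix $k$, let $n\coloneqq\dim\tau_k$ and write $s_g\coloneqq\bar\tau_k(g)$. We identify $K\otimes\C^n$ with the Hilbert--Schmidt operators $\C^n\to K$, so that $y_g\otimes\tau_k(g)$ acts by $Y\mapsto y_gYs_g^*$. There are unit vectors $Y,Y'$ such that, with $Y_g\coloneqq y_gYs_g^*$, the average of $\re\langle Y_g,Y'\rangle$ over $\Sigma$ exceeds $1-2\delta$. The average of $\|Y_g-Y'\|_2^2$ is then less than $4\delta$, so
\[\|Y_g-Y'\|_2\leq\eta\qquad\text{and}\qquad\re\langle Y_g,Y_1\rangle\geq1-2\eta\qquad(g\in\Sigma)\,.\]

We claim that $Y$ is close to a multiple of an isometry. We have $\|Y_g^*Y_g-Y'^*Y'\|_1\leq2\eta$, and the positive operator $s_gY^*Ys_g^*-Y_g^*Y_g$ has trace $1-\|Y_g\|_2^2\leq2\eta$. The Powers--St{\o}rmer inequality \cite[Proposition 6.2.4]{BO08} gives $\|s_g|Y|s_g^*-|Y'|\|_2\leq2\sqrt\eta$. Comparing with $g=1$ we get
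\[\bigl\|s_g|Y|s_g^*-|Y|\bigr\|_2\leq4\sqrt\eta\,.\]
By \eqref{eq:gap} and Schur's lemma, $|Y|$ has distance at most $\sqrt\eta/\kappa$ from the scalars. Being a positive unit vector, it has distance at most $2\sqrt\eta/\kappa$ from $n^{-1/2}1$. Writing $Y=J|Y|$ with an isometry $J\colon\C^n\to K$, we conclude that $\|Y-n^{-1/2}J\|_2\leq2\sqrt\eta/\kappa$.

Let $\varphi_k(c)\coloneqq J^*cJ$. Replacing $Y$ by $n^{-1/2}J$ in both entries of $\langle Y_g,Y_1\rangle$ and using \eqref{eq:delta}, we obtain
\begin{equation}\label{eq:correlation}
\re\tr\bigl(\varphi_k(y_1^*y_g)\,\bar\tau_k(g)^*\bigr)>1-\kappa\qquad(g\in\Sigma)\,.
\end{equation}

Now let $k$ run along a free ultrafilter. Let $\mathcal R$ and $\mathcal R'$ be the tracial ultraproducts of the matrix algebras containing the $\bar\tau_k(G)$ and the $\bar\tau'_k(G)$, respectively. By the assumption on the characters, $G$ generates a copy of its group von Neumann algebra in each of them. We compose $(\varphi_k)\colon\Cs(\F_\infty)\to\mathcal R$ with the trace preserving conditional expectation onto the first copy and then identify it with the second. The result is a unital completely positive map into $\mathcal R'$. By Kirchberg's theorem it lifts to a sequence $(\varphi'_k)$ of unital completely positive maps into the matrix algebras.

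These operations preserve the trace pairing with elements of $G$. So \eqref{eq:correlation} shows that, for some $k$,
\[\frac1{|\Sigma|}\sum_{g\in\Sigma}\re\tr\bigl(\varphi'_k(y_1^*y_g)\,\bar\tau'_k(g)^*\bigr)>1-2\kappa\,.\]
The left hand side is the real part of the coefficient of $(\varphi'_k\otimes\id)\bigl((y_1^*\otimes1)M(y,\tau'_k)\bigr)$ at the unit vector corresponding to the normalized identity matrix. It is therefore at most $\|M(y,\tau'_k)\|\leq\|M(u,\tau'_k)\|$.
\end{proof}

\begin{thm}\label{thm:LLP}
Let $X$ be a set with a filter and let $B_x$, $x\in X$, be \Cs-algebras which embed locally into $\Cs(\F_\infty)$. Then the finitely generated algebra $A$ of Definition~\ref{defn:A} does not embed into $\Ca(X;B_x)$. Here neither the algebras nor the embedding are required to be unital.
\end{thm}

\begin{proof}
Suppose that it does. The image of the unit is represented by a family of projections. After passing to the corresponding corners we may assume that everything is unital. By Proposition~\ref{prop:patterns}, some $B_x$ contains a witness $u$.

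Since $3\in H$, Theorem~\ref{thm:rigidity} shows that all scalar matrices $3^k$ are present in $u$ and all matrices $3^kh(w_*)$ are absent. Choose an irreducible summand $\tau_k$ of $\rho_{3^k}$ with $\|M(u,\tau_k)\|>1-\delta$, and let $\tau'_k\coloneqq\rho_{3^kh(w_*)}$. By Lemma~\ref{lem:regular} we can apply Lemma~\ref{lem:comparison}. It gives $\|M(u,\tau'_k)\|>1-2\kappa$ for some $k$, which contradicts absence.
\end{proof}

\begin{cor}\label{cor:LLP}
No \Cs-algebra with the LLP is locally universal. Furthermore, $A$ embeds into no inductive limit, over any directed set and with any connecting maps, of algebras which embed locally into $\Cs(\F_\infty)$.
\end{cor}

\begin{proof}
Ultrapowers are generalized asymptotic algebras. An inductive limit $\varinjlim_{m\in\fm}B_m$ embeds into $\Ca(\fm;B_m)$ by sending an element of $B_m$ to the net of its images.
\end{proof}

\begin{conclusion}
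Finitely many norm estimates on finitely many unitaries force a \Cs-algebra to fail the local lifting property, to have no computable presentation, and to carry a pattern which the generic \Cs-algebra omits. Every locally universal \Cs-algebra satisfies these estimates, so none of them can take over the role once expected of $\cO_2$.
\end{conclusion}

\end{document}
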